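\documentclass[10pt, reqno]{amsart}

\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\den}{den}

\title[Roth's theorem with square differences]{Roth's theorem with square differences beyond the logarithmic barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $r(N)$ be the largest size of a subset of $\{1,\dots,N\}$ containing no progression $x,x+y^2,x+2y^2$ with $y\neq0$. We prove that $r(N)\ll N\exp(-c(\log\log N)^2/\log\log\log N)$. In particular, every set of positive integers with divergent reciprocal sum contains such a progression.
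\end{abstract}

\maketitle

\section{Introduction}

The polynomial Szemer\'edi theorem of Bergelson and Leibman \cite{BL} implies that a set of integers of positive upper density contains arbitrarily long arithmetic progressions whose common difference is a nonzero square. Their proof gives no bounds, and finding good ones is a well known problem even for three terms.

Let $r(N)$ be the largest size of a subset of $\{1,\dots,N\}$ containing no progression
\begin{equation}\label{eq:pattern}
x,\quad x+y^2,\quad x+2y^2\qquad(y\neq0).
\end{equation}
This combines two classical problems. For the pattern $x,x+y^2$, S\'ark\"ozy \cite{Sar} saved a power of $\log N$ in 1978, and Pintz, Steiger and Szemer\'edi \cite{PSSz} saved more than any such power. Green and Sawhney \cite{GS} reached the density $\exp(-c\sqrt{\log N})$, and a power saving has been announced in \cite{OAI1}. For ordinary three-term progressions, Bloom and Sisask \cite{BS1} passed the density $1/\log N$ in 2020, which proved the first case of Erd\H os's conjecture on sets with divergent reciprocal sum. Kelley and Meka \cite{KM} then reached $\exp(-(\log N)^c)$. An extension to longer progressions has been announced in \cite{OAI2}.

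Much less is known about \eqref{eq:pattern}. In 2002 Green \cite{Gr} saved a power of $\log\log N$ when the difference is only required to be a sum of two squares. In 2017 Prendiville \cite{Pre} proved
\begin{equation}
r(N)\ll N(\log\log N)^{-c}.
\end{equation}
Peluse, Sah and Sawhney \cite{PSS} treated the difference $y^2-1$ by transference from ordinary progressions, and Altman and Sawhney \cite{AS} treated all polynomial differences without constant term. See \cite{KMTT} for versions with shifted primes. To our knowledge, no bound $r(N)\ll N(\log N)^{-c}$ has been obtained. We save more than any power of $\log N$.

\begin{theorem}\label{thm:main}
There is $c>0$ such that for large $N$,
\[
r(N)\leq N\exp\Big(-c\,\frac{(\log\log N)^2}{\log\log\log N}\Big).
\]
\end{theorem}

Summing over dyadic intervals gives the analogue of Erd\H os's conjecture for \eqref{eq:pattern}.

\begin{corollary}
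Every set of positive integers with divergent reciprocal sum contains a progression \eqref{eq:pattern}.
\end{corollary}

We do not reach a bound of the shape $N\exp(-(\log N)^c)$, which by Behrend's construction would be optimal up to the value of $c$.

The first part of the proof replaces the squares by a truncated singular series. Let $\square(d)=2\sqrt d$ if $d$ is a positive square and $\square(d)=0$ otherwise. Put
\[
A_q(d)=\frac1q\sum_{\substack{a\bmod q\\(a,q)=1}}\ \sum_{y\bmod q}e\Big(\frac{a(y^2-d)}q\Big),\qquad \fS_R(d)=\sum_{q\leq R}A_q(d).
\]
Fix a smooth $\psi\geq0$ supported in $[1/2,3]$ and equal to $1$ on $[1,2]$.

\begin{theorem}\label{thm:transfer}
There are $c,C>0$ such that for $(\log N)^C\leq R\leq N^c$ and all $1$-bounded $f_0,f_1,f_2$ supported in $[-10N,10N]$,
\[
\sum_{n,d}f_0(n)f_1(n+d)f_2(n+2d)\,\psi(d/N)\big(\square(d)-\fS_R(d)\big)\ll N^2R^{-c}.
\]
\end{theorem}

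We prove this by the degree lowering method of Peluse and Prendiville \cite{Pel,PP}. As in \cite{PSS}, the method is reduced to a statement about quadratic structure. We prove that statement without nilsequences, which keeps the bounds polynomial.

The second part counts progressions with the weight $\fS_R(d)$ in a set of density $\delta$. A direct comparison of $\fS_R$ with a constant requires removing the primes up to a power of $1/\delta$ by a $W$-trick, and this forces $\delta\geq(\log N)^{-c}$. We remove only the primes up to $w$, where
\begin{equation}\label{eq:par}
L=\log(1/\delta),\qquad w=\exp\big(C_1\sqrt{L\log L}\big).
\end{equation}
The larger primes are handled by a moment estimate. It combines the graph form of the Kelley--Meka method, due to Kelley, Lovett and Meka \cite{KLM}, with hypercontractivity for global functions \cite{KLLM,KLMa}, which Green and Sawhney \cite{GS} first applied to square differences.

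Section \ref{sec:prelim} collects preliminary results, and Section \ref{sec:tri} contains the weighted count. Theorem \ref{thm:transfer} is proved in Section \ref{sec:transfer} and Theorem \ref{thm:main} in Section \ref{sec:main}. The letters $c,C$ denote positive absolute constants which may change from line to line.

\section{Preliminary results}\label{sec:prelim}

The function $A_q(d)$ is real and multiplicative in $q$, and its Fourier coefficients are $O(q^{-1/2})$. We have $A_2=0$, and for odd squarefree $r$ the function $A_r$ is the Jacobi symbol $\chi_r$. The sum $\nu_Q(d)=\sum_{q\mid Q}A_q(d)$ counts the square roots of $d$ modulo $Q$. By Hensel's lemma, $A_{p^a}=\nu_{p^a}-\nu_{p^{a-1}}$ satisfies
\begin{equation}\label{eq:local}
A_{p^a}(d)\ll 1_{p^{a-1}\mid 4d}\ p^{\lfloor\min(a,v_p(d))/2\rfloor},\qquad \E_d|A_{p^a}(d)|\ll p^{-\lfloor a/2\rfloor}.
\end{equation}
Each $q$ with $A_q\neq0$ is uniquely $q'r$, with $q'$ powerful and $r$ odd, squarefree and coprime to $q'$. By \eqref{eq:local},
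\begin{equation}\label{eq:powerful}
\sum_{q'\leq R\text{ powerful}}\E_d|A_{q'}(d)|\ll(\log R)^C.
\end{equation}

Write $\den\theta$ for the denominator of $\theta\in\mathbb Q/\Z$. A random integer $x$ is \emph{$Q$-uniform at} a set of primes $\cP$ if $|\E e(\theta x)|\leq1/Q$ whenever $1<\den\theta\leq Q$ and all prime factors of $\den\theta$ lie in $\cP$. We omit $\cP$ when it contains all primes. Suppose $Q\geq16$, and let $q\leq Q^{1/4}$ be composed of primes of $\cP$. Then each class modulo $q$ has probability between $1/(2q)$ and $2/q$. Conditioned on such a class, $x$ is $Q^{1/2}$-uniform at the primes of $\cP$ not dividing $q$. For a function $u$ of $x$ we write $\widehat u(\theta)=\E u(x)e(-\theta x)$.

The next two lemmas are crude forms of the inequalities in \cite{KLLM,KLMa,GS}. On a finite product probability space with coordinates $\xi_p$, call $g_V$ \emph{pure} if it depends only on the coordinates in $V$ and has mean zero in each of them.

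\begin{lemma}\label{lem:hyper}
Let $\ell\geq1$ and $g=\sum_{|V|\leq\ell}g_V$ with each $g_V$ pure. Put
\[
\sigma^2=\max_{U,a}\sum_{V\supset U}\E\big(|g_V|^2\mid\xi_U=a\big).
\]
Then $\|g\|_m\leq(Cm)^\ell\sigma$ for even $m$.
\end{lemma}

\begin{proof}
We use Bourgain's symmetrization. Let $\xi'$ be an independent copy of $\xi$ and put $D_V=\sum_{S\subset V}(-1)^{|S|}g_V(\xi'_S,\xi_{V\setminus S})$. Then $g_V=\E_{\xi'}D_V$, and exchanging $\xi_p$ with $\xi'_p$ changes the sign of $D_V$ when $p\in V$. Making these exchanges at random and applying Bonami's inequality, we get
\[
\|g\|_m\leq m^{\ell/2}\Big\|\Big(\sum_V|D_V|^2\Big)^{1/2}\Big\|_m.
\]
Given the values of $\xi_U,\xi'_U$, the expectation of $\sum_{V\supset U}|D_V|^2$ is at most $4^\ell\sigma^2$. Expand $\E(\sum|D_V|^2)^{m/2}$ and sum over the last set $V$. It meets the union of the earlier sets in one of at most $(em)^\ell$ subsets $U$, so this sum contributes a factor at most $(4em)^\ell\sigma^2$. Repeating this $m/2$ times proves the lemma.
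\end{proof}

\begin{lemma}\label{lem:level}
Let $\cP$ be a set of primes at most $R$, and let $\mathcal D$ be the set of products of at most $\ell$ distinct primes of $\cP$, where $\ell\geq1$. Let $m$ be even and let $x$ be $R^{4\ell m}$-uniform at $\cP$. Suppose that $0\leq u\leq e^m$, $M\geq1$, and $\E(u(x)\mid x\equiv a\bmod r)\leq M$ for all $r\in\mathcal D$ and all $a$. Then
\[
\sum_{\den\theta\in\mathcal D}|\widehat u(\theta)|^2\leq(Cm)^{2\ell}M^2.
\]
\end{lemma}

\begin{proof}
For $r\in\mathcal D$, the function $g_r(b)=\sum_{\den\theta=r}\widehat u(\theta)e(\theta b)$ is pure on $\prod_{p\in\cP}\Z/p\Z$. Define $\sigma$ as in Lemma \ref{lem:hyper}. The sum to be estimated is at most $\sigma^2$.

Let the maximum be attained at a class $a\bmod r_0$. Let $g$ be the function of the coordinates $p\nmid r_0$ obtained by restricting $\sum_{r_0\mid r}g_r$ to this class. Then $\|g\|_2=\sigma$, and $\|g\|_m\leq(Cm)^\ell\sigma$ by Lemma \ref{lem:hyper}. By orthogonality,
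\[
\sigma^2=\E\,u(x)\overline{g(x)}\prod_{p\mid r_0}(p1_{p\mid x-a}-1)\leq\sum_{r\mid r_0}\E\,r1_{r\mid x-a}\,u(x)|g(x)|.
\]
The Fourier coefficients of $g$ have absolute sum at most $R^\ell\sigma$. So uniformity gives $\E\,r1_{r\mid x-a}|g(x)|^m\leq\|g\|_m^m+\sigma^m$. By H\"older's inequality and $u\leq e^m$, each of the at most $2^\ell$ terms above is $O(M(Cm)^\ell\sigma)$.
\end{proof}

From now on $C_1$ in \eqref{eq:par} is a large constant, and $\delta$ is small in terms of all constants. Put
\[
\eps=1/w,\qquad T=w^{10},\qquad R_0=e^{100L},\qquad j_0=\lceil\log R_0/\log w\rceil.
\]
Our choice of $w$ ensures that
\begin{equation}\label{eq:j0}
L^{j_0}\leq w^{200/C_1^2}.
\end{equation}

A function $f(x,y)$ of two independent random variables is \emph{$T'$-spread} if $0\leq f\leq e^L$ and
\begin{equation}\label{eq:spread}
\E f(x,y)a(x)b(y)\leq(1+\eps)\,\E a(x)\,\E b(y)+e^{-T'}
\end{equation}
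for all $a,b$ with values in $[0,1]$. Conditioning each variable on an event of probability at least $1/Q$ lowers $T'$ by at most $2\log Q$.

\begin{lemma}\label{lem:grid}
If $f$ is $T'$-spread and $T'\geq3klL$, then for independent copies $x_i,y_j$,
\[
\E\prod_{i\leq k}\prod_{j\leq l}f(x_i,y_j)\leq2(1+\eps)^{kl}.
\]
\end{lemma}

\begin{proof}
Remove the factors one at a time by \eqref{eq:spread}. Each removal costs a factor $1+\eps$ and an additive error at most $e^{klL-T'}$.
\end{proof}

\section{Weighted sums over triangles}\label{sec:tri}

Let $x,y,z$ be independent random integers, let $f(x,y)$ and $g(y,z)$ be real functions, and let $k$ be a real periodic function on $\Z$. Put
\[
F_k^*(x,z,s)=\E_yf(x,y)g(y,z)k(s+y),\qquad F_k(x,z)=F_k^*(x,z,x+z).
\]
In norms of $F_k^*$, the variable $s$ is uniform modulo the period of $k$ and independent of $x,z$. We first compare $F_k$ with $F_k^*$.

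Let $m$ be even, let $\y=(y_1,\dots,y_m)$ consist of independent copies of $y$, and put
\[
u_\y(x)=\prod_if(x,y_i),\qquad v_\y(z)=\prod_ig(y_i,z),\qquad \prod_ik(s+y_i)=\sum_\theta\widehat k_\y(\theta)e(\theta s).
\]
Let $\cK(\y)=\max_\theta(\den\theta)^{1/4}|\widehat k_\y(\theta)|$. Let $\cE(u)^2=\sum_\theta|\widehat u(\theta)|^2$, where $\theta$ runs over the set of sums of $m$ frequencies of $k$. Finally put
\[
\mathcal J=\E_\y\,\cK(\y)\,\cE(u_\y)\,\cE(v_\y).
\]
We have $\E F_k^m=\sum_\theta I(\theta)$, where
\[
I(\theta)=\E_\y\,\widehat k_\y(\theta)\widehat u_\y(-\theta)\widehat v_\y(-\theta)=\E\,F_k^*(x,z,s)^m\,e(\theta(x+z-s)).
\]
Estimate the first expression by Cauchy--Schwarz, either for all $\theta$ or only for $\den\theta>\Lambda$. For the at most $\Lambda^2$ remaining $\theta$ use the second expression. This gives, for $\Lambda\geq1$,
\begin{equation}\label{eq:decouple}
\|F_k\|_m^m\leq\mathcal J,\qquad\|F_k\|_m^m\leq\Lambda^2\|F_k^*\|_m^m+\Lambda^{-1/4}\mathcal J.
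\end{equation}

\begin{lemma}\label{lem:tail}
Let $|f|,|g|\leq1$ and $R\geq2$, and let $x,y,z$ be $R^{10}$-uniform. If $k$ is the sum of $A_q$ over any set of $q\in(R/2,R]$, then $\|F_k\|_2\ll R^{-1/20}$.
\end{lemma}

\begin{proof}
Take $m=2$. By uniformity, the characters $e(\theta x)$ with $\den\theta\leq R^2$ have a Gram matrix of norm at most $2$, and the same holds for $y$ and $z$. Hence $\cE(u_\y),\cE(v_\y)\leq2$ and $\|F_k^*\|_2^2\ll1/R$. The lemma will follow from \eqref{eq:decouple} with $\Lambda=R^{4/9}$ once we show that $\E\cK\ll(\log R)^C$.

Put $h=y_2-y_1$. A pair $q_1,q_2$ contributes at most $\prod_p|c_p|$ to $|\widehat k_\y(\theta)|$, where
\[
c_p=\E_sA_{p^a}(s)A_{p^b}(s+h)e(-\theta_ps),\qquad p^a\|q_1,\quad p^b\|q_2,
\]
and $\theta_p$ is the $p$-part of $\theta$. Let $p^i\|(q_1,q_2,h)$, and by symmetry let $a\geq b$. Then $c_p=0$ unless $\den\theta_p\leq p^a$. If $a=1$, we have $c_p\ll p^{-1/2}$ for $\theta_p\neq0$ by Weil's bound, and $|c_p|\leq p^{i-1}$ for $\theta_p=0$. If $a\geq2$, then \eqref{eq:local} shows that wherever the product is nonzero, one of its two factors $A$ is $O(p^{\lfloor i/2\rfloor})$. When $a>b$ this is true of the second factor. Thus $c_p\ll p^{\lfloor i/2\rfloor-\lfloor a/2\rfloor}$.

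For fixed $i$, the sum of these bounds over $a,b$ is $O(p^{\lfloor i/2\rfloor}(\den\theta_p)^{-1/4})$. When $i=0$ the implied constant may be replaced by $1+O(1/p)$. Therefore
\[
\cK(\y)\ll(\log R)^C\sum_{n\mid h,\ n\leq R}\ \prod_{p^i\|n}Cp^{\lfloor i/2\rfloor}.
\]
Since $\PP(n\mid h)\leq2/n$, the required bound follows.
\end{proof}

For a set $\cR$ of odd squarefree integers, put $k_\cR=\sum_{r\in\cR}\chi_r$.

\begin{lemma}\label{lem:kernel}
Suppose each $r\in\cR$ is at most $R$ and has at most $j$ prime factors, all in $\cP$, where $j\geq1$ and $R\geq2$. Let $m,t$ be even, let $y$ be $R^{4mt}$-uniform at $\cP$, and let $k=k_\cR$. Then
\[
\|\cK\|_t\leq R^{2m/t}(Ctm^2)^{jm}\log R.
\]
\end{lemma}

\begin{proof}
Fix $\theta$, and first suppose that $\y$ is exactly uniform modulo the period of $k$. We have
\[
\widehat k_\y(\theta)=\sum_{r_1,\dots,r_m\in\cR}\prod_pc_p,\qquad c_p=\E_se(-\theta_ps)\prod_{i:\,p\mid r_i}\chi_p(s+y_i).
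\]
We may assume that $\den\theta$ is squarefree and divides $r_1\cdots r_m$. If $p\mid\den\theta$, Weil's bound gives $|c_p|\leq mp^{-1/2}$. Fix $\y$ modulo these primes, and let $V$ be the set of the other primes dividing $r_1\cdots r_m$. For $p\in V$, the function $c_p$ of $\y\bmod p$ is bounded by $1$ and has mean zero. Since $\E_y\chi_p(s+y)\chi_p(s'+y)=1_{s=s'}-1/p$, it also has $\E c_p^2\leq2/p$.

The terms with a given $V$ form a pure function, and there are at most $(em)^{jm}$ of them. Hence Lemma \ref{lem:hyper} applies with $\ell=jm$ and
\[
\sigma^2\leq(em^2)^{2jm}(\den\theta)^{-1}\prod_{p\leq R}(1+2/p).
\]
It gives $\|\widehat k_\y(\theta)\|_t\leq(Ctm^2)^{jm}(\den\theta)^{-1/2}\log R$.

Now $|\widehat k_\y(\theta)|^t$ is a trigonometric polynomial in $\y$, with denominators at most $R^t$ and coefficients of absolute sum at most $R^{2mt}$. So passing to the actual law of $\y$ changes its mean by at most $R^{-2mt}$. It remains to sum over the at most $R^{2m}$ values of $\theta$, each of which has $\den\theta\leq R^m$.
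\end{proof}

\begin{corollary}\label{cor:crude}
Let $m$ be even, $\kappa>0$ and $|f|,|g|\leq1$. If $x,y,z$ are $R^{C(m,\kappa)}$-uniform, then $\|F_{\fS_R}\|_m\ll_{m,\kappa}R^\kappa$.
\end{corollary}

\begin{proof}
Write $\fS_R=\sum_{q'}A_{q'}k_{\cR(q')}$, with $q'$ powerful and the elements of $\cR(q')$ coprime to $q'$. For each $q'$, condition $x,y,z$ on classes modulo $q'$. By \eqref{eq:powerful} it suffices to treat $k=k_{\cR(q')}$ for the conditioned variables. As before $\cE(u_\y),\cE(v_\y)\leq2$. Now use the first bound in \eqref{eq:decouple} and Lemma \ref{lem:kernel}, with $t$ large and $j\ll\log R/\log\log R$.
\end{proof}

For spread functions we need a bound which loses no power of $\delta$.

\begin{lemma}\label{lem:relative}
Let $\cP$ be a set of primes in $(w,R_0]$, and let $\cR$ be a set of squarefree integers in $(1,R_0]$ composed of primes of $\cP$. Let $x,y,z$ be $e^w$-uniform at $\cP$. Suppose $f(x,y)$, $g(y,z)$ and $h(x,z)$ are $T/2$-spread and have means at least $1-\eta$, where $\eps\leq\eta\leq1$. Then
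\[
\E\,fgh\,\big(1+k_\cR(x+y+z)\big)=1+O(L^{Cj_0}\eta^{1/36}).
\]
\end{lemma}

\begin{proof}
Write $k=k_\cR$ and $j=j_0$, so that each $r\in\cR$ has at most $j$ prime factors. Choose even $m,t$ with $\log R_0\leq m\ll L$ and $2jm\log R_0\leq t\ll L^3$.

\emph{A bound for $\mathcal J$.} Let $M(\y)-1$ be the largest conditional mean of $u_\y$ on a class modulo a product of at most $jm$ distinct primes of $\cP$. There are at most $e^t$ such classes. On each, the $t$-th moment of the conditional mean is at most $2(1+\eps)^{mt}\leq2e^t$ by Lemma \ref{lem:grid}. Hence $\|M\|_t\ll1$. Since $u_\y\leq e^{m^2}$, Lemma \ref{lem:level} gives $\cE(u_\y)\leq(Cm^2)^{jm}M(\y)$. The same argument applies to $v_\y$. By Lemma \ref{lem:kernel} and H\"older's inequality,
\begin{equation}\label{eq:J}
\mathcal J\leq L^{Cjm}.
\end{equation}
This remains true if $f,g$ are replaced by smaller nonnegative functions. In particular $\|F_k\|_m\leq L^{Cj}$. Also $\|F_1\|_m\ll1$, by Cauchy--Schwarz and Lemma \ref{lem:grid}.

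\emph{Removing atypical vertices.} Spreadness and the lower bound for the mean give $\E_x|\E_yf-1|\ll\eta$. So the set $X_0$ of $x$ with $|\E_yf-1|\leq\sqrt\eta$ has probability $1-O(\sqrt\eta)$. Define $Z_0$ in the same way from $g$. The mass of $h$ outside $X_0\times Z_0$ is $O(\sqrt\eta)$. Since $h\leq e^m$, H\"older's inequality shows that this region contributes $O(\eta^{1/4}L^{Cj})$. It also shows that it now suffices to prove
\begin{equation}\label{eq:goal}
\|1_{X_0\times Z_0}(F_1-1)\|_m+\|1_{X_0\times Z_0}F_k\|_m\ll L^{Cj}\eta^{1/36}.
\end{equation}

We use the positivity argument of \cite{KM,KLM}. Put
\[
\Gamma(x,x')=1_{X_0}(x)1_{X_0}(x')\,\E_y(f(x,y)-1)(f(x',y)-1).
\]
Apply Lemma \ref{lem:grid} to a $2\times\lceil w^4\rceil$ grid. It shows that $\E_yf(x,y)f(x',y)\leq1+4\eps$ outside an event of probability $e^{-w^2}$. Outside this event $\Gamma\leq6\sqrt\eta$, and $|\Gamma|\leq e^{2L}$ everywhere. As $\Gamma$ is positive semidefinite, $\E\Gamma^{m+1}\geq0$. Hence $\|\Gamma\|_m\leq\|\Gamma\|_{m+1}\ll\sqrt\eta$.

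Let $b(y)$ be real with $|b|\leq1$. Expanding the $m$-th power and applying Cauchy--Schwarz in $\y$, we get
\[
\|1_{X_0}\E_y(f-1)gb\|_m\leq\|\Gamma\|_m^{1/2}\,\|\E_yg(y,z)g(y,z')\|_m^{1/2}\ll\eta^{1/4}.
\]
Similarly $\|1_{Z_0}\E_y(g-1)b\|_m\ll\eta^{1/4}$. Therefore
\begin{equation}\label{eq:test}
\|1_{X_0\times Z_0}(\E_yfgb-\E b)\|_m\ll\eta^{1/4}.
\end{equation}
Taking $b=1$ deals with the first term of \eqref{eq:goal}.

\emph{A bound for $F_k^*$.} Fix $(x,z)\in X_0\times Z_0$ and put $\lambda(y)=f(x,y)g(y,z)$. Then $F_k^*=\sum_{r\in\cR}G_r(s)$, where $G_r(s)=\E_y\lambda(y)\chi_r(s+y)$ is pure. Let $H(x,z)=\max_{r,s}|G_r(s)|$. Let $M'(x,z)-1$ be the largest conditional mean of $\lambda$ on a class modulo a product of at most $j$ distinct primes of $\cP$.

Condition on $s\equiv a\bmod r_0$ and put $\lambda'(y)=\lambda(y)\chi_{r_0}(a+y)$. If $r=r_0r_1$ with $r_1>1$, then $r_1>w$, and the conditional mean of $G_r^2$ is
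\[
\frac1{r_1}\sum_{\den\theta=r_1}|\widehat{\lambda'}(\theta)|^2.
\]
Apply Lemma \ref{lem:level} to the positive and negative parts of $\lambda'$. The sum of these means over $r_1>1$ is then at most $w^{-1}L^{Cj}M'^2$. The term $r=r_0$ is at most $H^2$. So by Lemma \ref{lem:hyper},
\[
\big(\E_sF_k^*(x,z,s)^m\big)^{1/m}\leq L^{Cj}(H+w^{-1/2}M').
\]
We have $\|M'\|_t\ll1$, by Cauchy--Schwarz, Lemma \ref{lem:grid} and summation over the classes. There are at most $R_0^2\leq e^{2m}$ pairs $(r,s\bmod r)$, and $|\E_y\chi_r(s+y)|\leq R_0e^{-w}$. Thus \eqref{eq:test} gives $\|1_{X_0\times Z_0}H\|_m\ll\eta^{1/4}$. We conclude that $\|1_{X_0\times Z_0}F_k^*\|_m\leq L^{Cj}\eta^{1/4}$.

Finally apply \eqref{eq:decouple} and \eqref{eq:J} to $f1_{X_0}$ and $g1_{Z_0}$, with $\Lambda=\eta^{-m/9}$. This proves \eqref{eq:goal}.
\end{proof}

\begin{corollary}\label{cor:count}
Let $R\geq\exp(w^2)$ and let $x,y,z$ be $R^{10}$-uniform. If $f,g,h$ are $T$-spread and have means at least $1-5\eps$, then $\E\,fgh\,\fS_R(x+y+z)\geq1/2$.
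\end{corollary}

\begin{proof}
Let $W$ be the product over $p\leq w$ of the largest power of $p$ not exceeding $R_0$. Call $q$ good if $q=q_0q_1$ with $q_0\mid W$, $q_1\leq R_0$ and $(q_1,W)=1$. Every $q\leq R_0$ is good, and every good $q$ is at most $R_0^{w+1}\leq R$. By Lemma \ref{lem:tail}, the other $q$ contribute $O(e^{3L}R_0^{-1/20})=O(\delta)$.

The sum of $A_q$ over good $q$ is $\sum_{q'}\nu_WA_{q'}(1+k_{\cR(q')})$. Here $q'\leq R_0$ is powerful and coprime to $W$, and $\cR(q')$ consists of squarefree integers in $(1,R_0]$ coprime to $Wq'$. Fix $q'$ and condition $x,y,z$ on classes $a,b,c$ modulo $Wq'$. Lemma \ref{lem:relative} applies with the least $\eta=\eta(a,b,c)\geq\eps$ for which the three conditional means are at least $1-\eta$.

Each conditional mean depends on only two of $a,b,c$. It is at most $1+2\eps$ and has average at least $1-5\eps$. Summing first over the third class, we get
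\[
\E\,|\nu_WA_{q'}|(a+b+c)\,\eta(a,b,c)\ll\eps\,\E_d|A_{q'}(d)|.
\]
By H\"older's inequality, the contribution of $q'$ is therefore
\[
\E\,(\nu_WA_{q'})(x+y+z)+O\big(L^{Cj_0}w^{-1/36}\,\E_d|A_{q'}(d)|\big).
\]
The first term is $1_{q'=1}+O(R^{-2})$ by uniformity. Now sum over $q'$, using \eqref{eq:powerful} and \eqref{eq:j0} with $C_1$ large.
\end{proof}

\section{Proof of Theorem \ref{thm:transfer}}\label{sec:transfer}

Choose a prime $P\in[100N,200N]$ and put $G=\Z/P\Z$ and $M=\sqrt N$. Functions on $G$ are also regarded as periodic functions on $\Z$. The \emph{Wiener norm} of a function is the sum of the absolute values of its Fourier coefficients. Put $\mu(d)=N^{-1}\psi(d/N)\square(d)$ and
\[
\Lambda(f_0,f_1,f_2)=\E_{n\in G}\sum_d\mu(d)f_0(n)f_1(n+d)f_2(n+2d).
\]
The $f_i$ are always $1$-bounded. Let $K\geq\log P$ be a parameter with $P\geq K^C$ for a sufficiently large $C$. A quantity is \emph{large} if its modulus is at least $K^{-O(1)}$, and \emph{few} means at most $K^{O(1)}$.

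We need the following case of the box norm bound of Kravitz, Kuca and Leng \cite[Theorem 1.1]{KKL}, which extends work of Peluse \cite{Pel}. It is the case of dimension one with the polynomials $y^2,2y^2$. The smooth weight is removed by partial summation.

\begin{lemma}\label{lem:PET}
There is an absolute $s$ such that if $\Lambda(f_0,f_1,f_2)$ is large, then the Gowers norm $\|f_0\|_{U^s(G)}$ is large.
\end{lemma}

Our aim is to replace $s$ by $2$. On a product of two or more finite sets, a \emph{cylinder product} is a product of $1$-bounded functions, each independent of at least one variable. We call $F$ \emph{biased} if $\E FB$ is large for some cylinder product $B$. For unimodular $F'$, write $F\approx F'$ if $F\overline{F'}$ is a linear combination of cylinder products whose coefficients have absolute sum $K^{O(1)}$.

Such relations may be multiplied and conjugated. They persist when the variables are replaced by functions of disjoint groups of new variables. If $F\approx F'$ and $F$ is biased, then $F'$ is biased. In particular, a unimodular $F\approx1$ is biased.

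There is a converse. Suppose $F$ is unimodular on a lattice $\Z^k$, with $F(\cdot+t)\approx F$ uniformly in $t$. If $F$ is biased on a box $J$, then $F\approx1$ on any box $J'$ with comparable sides. Indeed, extending $B$ by zero outside $J$, we have
\begin{equation}\label{eq:bias}
\overline{F(y)}\sum_{t\in J}F(t)B(t)=\sum_{t\in J-J'}\overline{F(y)}F(y+t)B(y+t)\qquad(y\in J').
\end{equation}

Call $\phi:G\to\frac1P\Z/\Z$ \emph{almost additive} if $\phi(u+v)-\phi(u)-\phi(v)$ takes few values. Put $\beta(u,v)=e(u\phi(v))$. This is a character in $u$. If $u$ depends on one group of variables and $v,v'$ on a disjoint group, then splitting according to the value of $\phi(v+v')-\phi(v)-\phi(v')$ gives
\begin{equation}\label{eq:add}
\beta(u,v+v')\approx\beta(u,v)\beta(u,v').
\end{equation}
We say that a $1$-bounded $Q$ on $G$ has \emph{type} $\phi$ if $\phi$ is almost additive and
\[
Q(u_1+\dots+u_8)\prod_{i<j}\overline{\beta(u_j,u_i)}
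\]
is a linear combination of products $b_1(u_1)\cdots b_8(u_8)$ of $1$-bounded functions, with coefficients of absolute sum $K^{O(1)}$. In particular $Q(u+v)\approx\beta(v,u)$. Types add under multiplication, and they are unchanged by translation and by multiplication by characters.

If $\Psi$ is a function on a finite abelian group and $\Psi(u+v)\approx1$, then $\Psi$ is a combination of convolutions of bounded functions. Its Wiener norm is therefore $K^{O(1)}$. This applies to any $Q$ whose type takes few values.

\begin{lemma}\label{lem:U3}
If $F$ is $1$-bounded and $\|F\|_{U^3}$ is large, then $\E FQ$ is large for some $Q$ having a type.
\end{lemma}

\begin{proof}
By Gowers's argument, in the form \cite[Proposition 5.4]{GT}, there are a set $H\subset G$ of large density and a map $\phi$ on $H$ with the following properties. For $h\in H$ the mean $\E_nF(n+h)\overline{F(n)}e(-n\phi(h))$ is large, and the graph $\Gamma$ of $\phi$ satisfies $|2\Gamma-2\Gamma|\leq K^{O(1)}P$. It follows that $\Gamma-2\Gamma$ has few points above each element of $G$. Cover $G$ by $H$ and few random translates of $H$, and extend $\phi$ by translating its domain. The extension is almost additive.

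For a suitable $1$-bounded $c(h)$, the operator
\[
\mathcal Tb(n)=\E_hc(h)e(-n\phi(h))b(n+h)
\]
has $\langle\mathcal TF,F\rangle$ large. Its adjoint has the same form, with $-\phi(-h)$ in place of $\phi(h)$. The $1$-bounded function $Q=(\mathcal T^*\mathcal T)^4F$ has $\langle Q,F\rangle\geq\|\mathcal TF\|_2^8$, and
\[
Q(n)=\E_{h_1,\dots,h_8}F\Big(n+\sum_ih_i\Big)\prod_{i=1}^8c_i(h_i)\,e\big(-(n+h_1+\dots+h_{i-1})\phi_i(h_i)\big),
\]
where $|c_i|\leq1$ and $\phi_i(h)$ is $\phi(h)$ or $-\phi(-h)$. Put $n=\sum u_i$ and $h_i=z_i-u_i$. For fixed $z$, the sum $\phi_i(z_i-u_i)+\phi(u_i)$ takes few values. Splitting according to these values shows that $Q$ has type $\phi$. Thus $\overline Q$ is as required.
\end{proof}

\begin{lemma}\label{lem:base}
If $Q$ has type $\phi$ and $\Lambda(Q,f_1,f_2)$ is large, then $\phi$ takes few values.
\end{lemma}

\begin{proof}
The norm $\|Q\|_2$ is large, and $|Q(u+v)|^2\approx\beta(v,u)\overline{\beta(u,v)}$. So the right side is biased, and \eqref{eq:bias} gives
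\begin{equation}\label{eq:sym}
\beta(u,v)\approx\beta(v,u).
\end{equation}

\emph{Removing $f_1$ and $f_2$.} For $t\in G^5$ put
\[
Y_t(n,d)=Q(n+d+t_0)\,\overline{Q(n+t_1)Q(n+t_2)Q(d+t_3)Q(d+t_4)}
\]
and $\Psi_t(n,d)=Q(n-d)Y_t(n,d)$. As a function of the two variables $(n,d)$ and $(n',d')$,
\[
\Psi_t(n+n',d+d')\approx\beta(n'-d',n-d)\beta(n'+d',n+d)\overline{\beta(n',n)^2\beta(d',d)^2}\approx1.
\]
So $\Psi_t$ has Wiener norm $K^{O(1)}$ on $G^2$. Also $\|Q\|_2^{10}Q(n-d)=\E_t\Psi_t\overline{Y_t}$. Shift $n$ by $-d$ in $\Lambda(Q,f_1,f_2)$, insert this identity, and expand $\Psi_t$ in characters. We find $t_3,t_4$ and $1$-bounded $f_1',f_2'$ for which
\[
\sum_d\mu(d)Q(d+t_3)Q(d+t_4)\,\E_nf_1'(n)f_2'(n+d)
\]
is large. The mean over $n$ has Wiener norm at most $1$ as a function of $d$. Hence $\sum_d\mu(d)Q_1(d)$ is large for some $Q_1$ of type $2\phi$.

\emph{A relation in four variables.} Write $d=(y_1+y_2+y_3+y_4)^2$ and remove the smooth weight by Fourier inversion. Then $Q_1((y_1+\dots+y_4)^2)$ is biased on $[-3M,2M]\times[1,M]^3$. Apply the definition of type to the eight terms $y_1^2+y_2^2$, $y_3^2+y_4^2$ and $2y_iy_j$ with $i<j$. After expanding by \eqref{eq:add}, we may discard every factor which omits a variable.

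Replace $\phi$ by $8\phi$, which affects neither \eqref{eq:sym} nor the conclusion. We find that
\[
H(y)=\beta(y_1y_2,y_3y_4)\,\beta(y_1y_3,y_2y_4)\,\beta(y_1y_4,y_2y_3)
\]
is biased. By \eqref{eq:add}, $H(\cdot+t)\approx H$. So \eqref{eq:bias} gives
\begin{equation}\label{eq:H}
H\approx1\quad\text{on }[0,M]^4.
\end{equation}

Let $Z(U,V)$ be the statement that $\phi([1,V])$ is covered by few arcs of length $1/U$. Since $P\ll M^2$, it is enough to prove $Z(M^2,M^2)$. We make three observations.

First, $Z(U,V)$ holds if a large proportion of $[-V,V]$ is mapped into one such arc. This follows from almost additivity, because few translates of that subset cover $[1,V]$.

Second, $Z(U,V)$ implies $\beta\approx1$ on $[-U,U]\times[1,V]$, by Taylor expansion on each arc. Conversely, if $\beta$ is biased on $[1,U]\times[1,V]$, then Cauchy--Schwarz gives $\|\phi(v)-\phi(v')\|\leq K^{O(1)}/U$ for a large proportion of pairs, and $Z(U,V)$ follows. By \eqref{eq:sym},
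\begin{equation}\label{eq:Zsym}
Z(U,V)\Longleftrightarrow Z(V,U).
\end{equation}

Third, put $\xi=\phi(ab)-\phi(a'b)-\phi(ab')+\phi(a'b')$. Suppose that for a large proportion of $a,a',b,b'\in[1,X]$,
\begin{equation}\label{eq:xi}
\|q\xi\|\leq K^{O(1)}/U\quad\text{for some }1\leq q\leq K^{O(1)}.
\end{equation}
Then $Z(U,X^2)$ holds. Indeed, $\xi-\phi((a-a')(b-b'))$ takes few values. The equation $ab=a'b'$ has $O(X^2\log X)$ solutions in $[-X,X]$, so any large proportion of the quadruples yields a large proportion of $[-X^2,X^2]$ as products $(a-a')(b-b')$. The first observation now applies.

\emph{Step 1: $Z(MX,X^2)$ holds for $X=M^{1/4}$.} Take variables $a_1,\dots,a_5\in[1,X]$ and $y\in[1,M/X^2]$. Put
\[
u_{ij}=y\prod_{l\neq i,j}a_l,\qquad E_{ij}=\beta(u_{ij},a_ia_j).
\]
For a triple $I=\{i,j,k\}$, substitute $(y\prod_{l\notin I}a_l,a_i,a_j,a_k)$ in \eqref{eq:H}. This gives $E_I:=E_{ij}E_{jk}E_{ik}\approx1$. Hence
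\begin{equation}\label{eq:K5}
E_{12}^6=E_{\{3,4,5\}}^2\prod_{I\supset\{1,2\}}E_I^2\prod_{|I\cap\{1,2\}|=1}E_I^{-1}\approx1.
\end{equation}
Apply Cauchy--Schwarz to duplicate $a_1$ and $a_2$. For a large proportion of the resulting quadruples, $e(6\xi ya_3a_4a_5)$ is biased. The standard Weyl estimate for multilinear phases gives \eqref{eq:xi} with $U=MX$.

\emph{Step 2: $Z(X,X^2)$ implies $Z(MX,X^2)$ for $M^{1/4}\leq X\leq M$.} Let $Y=P^{10}$ and $D=YX^2/M$, and now take $y\in[1,Y]$. Put $u_{ij}=\lfloor D^{-1}y\prod_{l\neq i,j}a_l\rfloor$, and use $y_I=\lfloor D^{-1}y\prod_{l\notin I}a_l\rfloor$ as the first variable in \eqref{eq:H}. The difference $y_Ia_k-u_{ij}$ lies in $[-X,X]$ and does not depend on $a_i,a_j$. So $Z(X,X^2)$ gives $\beta(y_Ia_k,a_ia_j)\approx E_{ij}$, and \eqref{eq:K5} holds again.

By $Z(X,X^2)$, a large proportion of pairs $(a_1,a_2)$ have $\phi(a_1a_2)$ in one arc of length $1/X$. The product of $E_{12}^6$ with the indicator of these pairs is biased. Duplicating $a_1,a_2$, we obtain a large proportion of quadruples for which $\xi$ has a representative with $|\xi|\leq2/X$ and $e(6\xi u_{12})$ is biased. The integer part in $u_{12}$ can now be dropped, at a cost $O(1/X)$. After duplicating $a_3,a_4,a_5$, we find an integer $v$ with $X^3K^{-O(1)}\leq|v|\leq X^3$ for which $\E_ye(6\xi vy/D)$ is large. Since $|6\xi v/D|<1/2$, this gives $|\xi|\leq K^{O(1)}/(MX)$, which is \eqref{eq:xi}.

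\emph{Step 3: $Z(M^{3/2},M^{3/2})$ implies $Z(M,M^2)$.} Restrict \eqref{eq:H} to positive $y_i$ with $y_1,y_2\leq\sqrt M$. The last two factors of $H$ are then $\approx1$, and hence so is the first. Duplicating $y_3,y_4$ as in Step 1 gives \eqref{eq:xi} with $U=X=M$.

We now combine the steps. Step 1 and \eqref{eq:Zsym} give $Z(M^{1/2},M)$, so Step 2 gives $Z(M^{3/2},M)$. By \eqref{eq:Zsym} this implies $Z(M^{3/4},M^{3/2})$, so Step 2 gives $Z(M^{7/4},M^{3/2})$. Step 3 now gives $Z(M,M^2)$, and Step 2 gives $Z(M^2,M^2)$.
\end{proof}

\begin{lemma}\label{lem:U2}
If $\Lambda(f_0,f_1,f_2)$ is large, then $\|f_0\|_{U^2}$ is large.
\end{lemma}

\begin{proof}
Reflection interchanges the roles of $f_0$ and $f_2$, so we may prove this for $f_2$ instead. Put
\begin{equation}\label{eq:F}
F(n)=\sum_d\mu(d)f_1(n+d)f_2(n+2d).
\end{equation}
Then $F=O(1)$, and $\Lambda(\overline F,f_1,f_2)=\|F\|_2^2$ is large. By Lemma \ref{lem:PET}, $\|F\|_{U^s}$ is large. We claim that if $t\geq0$ and $\|F\|_{U^{t+3}}$ is large, then so is $\|F\|_{U^{t+2}}$.

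For $t=0$, Lemmas \ref{lem:U3} and \ref{lem:base} show that $F$ correlates with a function of Wiener norm $K^{O(1)}$, which proves the claim.

Let $t\geq1$. For $h\in G^t$ let $\Delta_hF$ be the $t$-fold multiplicative derivative, and put $|h|=\sum h_i$. By Lemma \ref{lem:U3}, for a large proportion of $h$ there is $Q_h$ of some type $\phi_h$ with $\E_n\Delta_hF\,Q_h$ large and positive. Put $Q_h=0$ for the other $h$. In $\E_{h,n}\Delta_hF\,Q_h$, expand the factor $F(n+|h|)$ by \eqref{eq:F}. Every other copy of $F$ is independent of some $h_i$, so $t$ applications of Cauchy--Schwarz remove them. We find that $\Lambda(Q',f_1',f_2')$ is large for a large proportion of $h^0,h^1\in G^t$. Here $f_1',f_2'$ are $1$-bounded and
\[
Q'=\prod_{\omega\in\{0,1\}^t}\mathcal C^{\omega_1+\dots+\omega_t}Q_{(h_1^{\omega_1},\dots,h_t^{\omega_t})},
\]
with $\mathcal C$ denoting conjugation. For these pairs $\|Q'\|_2$ is large, and by Lemma \ref{lem:base} the type of $Q'$ takes few values.

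Fix a suitable $h^1$, and write $h=h^0$ and $Q'=Q_hQ''_h$. For every $v\in G$, the function $Q_h\,Q''_h(\cdot+v)$ has the same type as $Q'$, and so has Wiener norm $K^{O(1)}$. Moreover
\[
\|Q''_h\|_2^2\,\E_n\Delta_hF\,Q_h=\E_{v,n}\big(\Delta_hF(n)\overline{Q''_h(n+v)}\big)\big(Q_h(n)Q''_h(n+v)\big).
\]
Hence $\E_h\|\Delta_hF\cdot\overline{Q''_h(\cdot+v)}\|_{U^2}^4$ is large for some $v$. Apart from $F(n+|h|)$, every factor here is independent of some $h_i$. Expanding the $U^2$ norm and applying Cauchy--Schwarz $t$ more times proves the claim.

It follows that $F$ has a large Fourier coefficient. With $\widehat\mu(\theta)=\sum_d\mu(d)e(\theta d)$, we have
\begin{equation}\label{eq:Fhat}
\widehat F(\xi)=\sum_{\theta\in\frac1P\Z/\Z}\widehat f_1(\xi-\theta)\widehat f_2(\theta)\widehat\mu(\xi+\theta).
\end{equation}
Counting solutions of $y_1^2+y_2^2=y_3^2+y_4^2$ gives $\sum_\theta|\widehat\mu(\theta)|^4\ll\log N$. By H\"older's inequality, $\|f_2\|_{U^2}$ is large.
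\end{proof}

We can now prove Theorem \ref{thm:transfer}. Put $\mu_R(d)=N^{-1}\psi(d/N)\fS_R(d)$, and define $F^R$ by \eqref{eq:F} with $\mu_R$ in place of $\mu$. It suffices to show that $E=F-F^R$ has $\|E\|_2\ll R^{-c}$.

Let $x,z$ be uniform on $[1,\sqrt N]$, and let $y$ have law proportional to $\psi(y/N)$. These variables are $N^{1/5}$-uniform. Take $f(x,y)=f_2(n+x+2y)$ and $g(y,z)=f_1(n+y-z)$. Then $F^R(n-x-2z)$ is a bounded constant times $F_{\fS_R}(x,z)$, up to an error $O(R^2N^{-1/2})$. Split $f_1,f_2$ into real and imaginary parts and average over $n$. Lemma \ref{lem:tail} and Corollary \ref{cor:crude} give
\begin{equation}\label{eq:FR}
\|F^R-F^{R'}\|_2\ll R'^{-1/20}\quad(1\leq R'\leq R),\qquad\|F^R\|_m\ll_{m,\kappa}R^\kappa,
\end{equation}
provided $R\leq N^{c(m,\kappa)}$.

Expanding $\mu_{R'}$ in characters and using the usual bound for three-term progressions, we get $\E F^{R'}f_0\ll R'^2\|f_0\|_{U^2}$. Combine this with \eqref{eq:FR}, choosing $R'$ optimally, and with Lemma \ref{lem:U2}. For every $1$-bounded $f_0$ we obtain
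\begin{equation}\label{eq:control}
\E Ef_0\ll(\|f_0\|_{U^2}+N^{-1})^{c_0}\log N
\end{equation}
with an absolute $c_0>0$.

The classical approximation to quadratic exponential sums \cite[Theorem 4.1]{Vau} gives $\sup_\theta|\widehat\mu-\widehat\mu_R|\ll R^{-1/2}$. By \eqref{eq:Fhat}, $\|\widehat E\|_\infty\ll R^{-1/2}$. Since $\|E\|_2\ll1$, it follows that $\|E\|_{U^2}\ll R^{-1/4}$.

Take $\kappa=c_0/16$ and an even $m\geq4+1/\kappa$. Put $E'=E1_{|E|\leq R^{2\kappa}}$. By \eqref{eq:FR}, $\|E-E'\|_2\ll R^{-1/2}$, so $\|E'\|_{U^2}\ll R^{-1/4}$. Applying \eqref{eq:control} to $f_0=R^{-2\kappa}\overline{E'}$ gives
\[
\|E\|_2^2\ll R^{-c_0/8}\log N+R^{-1/2}.
\]
This proves Theorem \ref{thm:transfer}.

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

It remains to find spread functions of uniform variables. The Bohr set with frequency set $\Theta\subset\mathbb R$, radius $\rho\leq1/4$ and length $N$ is
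\[
B(\Theta,\rho,N)=\{n\in\Z:\ |n|\leq\rho N,\ \|\theta n\|\leq\rho\text{ for all }\theta\in\Theta\}.
\]
It has at least $(\rho/2)^{|\Theta|+1}N$ elements. All our Bohr sets will have $|\Theta|$ and $\log(1/\rho)$ at most $w^{O(1)}$, and hence at most $e^w$. A \emph{refinement of cost $\lambda$} adds at most $\lambda$ frequencies, divides the radius by a factor in $[1,e^\lambda]$, and keeps the length. Let $\fm(\cA,B)$ be the largest density of a set $\cA\subset\Z$ on a translate of $B$.

Put $\eps_1=\eps/5$, $\eta=e^{-10T}$ and $k=\lceil T/\eps_1^2\rceil$. Call $B=B(\Theta,\rho,N)$ \emph{stable} if
\[
|B(\Theta,\rho+\eta^2\rho,N)|\leq(1+\eta)|B|.
\]
A shift by an element of $B(\Theta,\eta^2\rho,N)$ then moves the uniform measure on $B$ by at most $2\eta$ in $\ell^1$. By the pigeonhole principle, any Bohr set can be made stable by dividing its radius by at most $2$. Let $B^+$ be a stable Bohr set with the same frequencies and length as $B$, and with radius in $[\eta^2\rho/40,\eta^2\rho/20]$.

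We use the following almost-periodicity theorem of Schoen and Sisask \cite[Theorem 5.4]{SS}.

\begin{lemma}\label{lem:SS}
Let $B=B(\Theta,\rho,N)$ and $K\geq2$. Let $A_1,A_2,S\subset[-N,N]$ be nonempty sets of integers with $|A_2+B|\leq K|A_2|$ and $|S|\leq K|A_1|$. Let $a_i$ be independent and uniform in $A_i$. Then $B$ has a refinement $B'$ of cost $O(\eps^{-2}\log^4(K/\eps)+\log(|\Theta|+2))$ such that
\[
|\PP(a_1-a_2+b\in S)-\PP(a_1-a_2\in S)|\leq\eps_1/10\qquad(b\in B').
\]
\end{lemma}

The theorem is stated in \cite{SS} for a regular Bohr set in a finite abelian group. We apply it in $\Z/P\Z$, with $P\asymp N$, to a regular Bohr set inside $B$ whose frequencies are $1/P$ and the elements of $\Theta$ rounded to multiples of $1/P$.

The next lemma is the sifting argument of Kelley and Meka \cite{KM}, carried out in Bohr sets as in \cite{BS2}. For stable $B$ put
\[
\|\cA\|_B=\Big(\E_{v,v'\in B^+}\big(\E_{u\in B}1_\cA(u+v)1_\cA(u+v')\big)^k\Big)^{1/(2k)}.
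\]

\begin{lemma}\label{lem:sift}
If $\alpha\geq e^{-2T}$ and $\|\cA\|_B\geq(1+\eps_1)\alpha$, then $\fm(\cA,B')\geq(1+\eps_1/5)\alpha$ for a stable refinement $B'$ of cost $w^{O(1)}$.
\end{lemma}

\begin{proof}
Let $c(v,v')$ be the inner mean, and put $V=B^+$. Since $|V+B^{++}|\leq2|V|$, there is a translate $V'=t+B^{++}$ with $t\in V+B^{++}$ such that
\[
\E_{v\in V,\,v'\in V'}c(v,v')^k\geq\tfrac12\big((1+\eps_1)\alpha\big)^{2k}.
\]
By stability, $c(v,v')=\gamma(v-v')+O(\eta)$, where $\gamma(n)=\E_{u\in B}1_\cA(u)1_\cA(u+n)$. Let $S$ be the set of $n\in V-V'$ with $\gamma(n)\geq(1+\eps_1)\alpha^2$. Then $|S|\leq2|V|$, and $c(v,v')\leq(1+3\eps_1/2)\alpha^2$ when $v-v'\notin S$.

Choose $u_1,\dots,u_k\in B$ at random. Let $A_1$ and $A_2$ be the intersections of $\bigcap_i(\cA-u_i)$ with $V$ and $V'$. A pair $(v,v')$ lies in $A_1\times A_2$ with probability $c(v,v')^k$. Hence for some choice,
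\[
|A_1||A_2|\geq\tfrac14\alpha^{2k}|V||V'|,\qquad\PP(a_1-a_2\in S)\geq1-\eps_1/10.
\]
Apply Lemma \ref{lem:SS} to $B^{+++}$ with $K=8\alpha^{-2k}$, and shrink the resulting $B'$ to a stable set. For some $n$,
\[
(1-\eps_1/5)(1+\eps_1)\alpha^2\leq\E_{b\in B'}\gamma(n+b)\leq\fm(\cA,B)\,\fm(\cA,B').
\]
So either $B$ or $B'$ has the required property.
\end{proof}

We deduce spreadness from this. Results of the same kind appear in \cite{FHHK,JLLOS}.

\begin{lemma}\label{lem:rect}
Let $\alpha\geq\delta$ and let $B$ be stable. Let $u,v$ be independent random integers whose laws are moved by at most $2\eta$ in $\ell^1$ by each element of $B$. If $f(u,v)=1_\cA(u+v)/\alpha$ is not $T$-spread, then $\fm(\cA,B')\geq(1+\eps_1/5)\alpha$ for a stable refinement $B'$ of cost $w^{O(1)}$.
\end{lemma}

\begin{proof}
By linearity, \eqref{eq:spread} fails with $b$ the indicator of some set $S_1$. Let $S$ be the set of $u$ with $\E(f(u,v)\mid v\in S_1)\geq1+5\eps_1$. Both $S$ and $S_1$ have probability at least $\delta e^{-T}$. Hence $\fm(S,B)\geq e^{-2T}$.

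Apply Lemma \ref{lem:sift} repeatedly to translates of $S$. After $O(T/\eps)$ steps we reach a stable refinement $B_1$ of cost $w^{O(1)}$ and a translate $S'=S-u_0$ with the following properties. The density $\sigma$ of $S'$ on $B_1$ is at least $e^{-2T}$, and $\|S'\|_{B_1}\leq(1+\eps_1)\sigma$.

Put $\Phi(v)=\E_{b\in B_1}1_{S'}(b)1_\cA(u_0+b+v)$. Then $\Phi\leq\sigma$, and the conditional mean of $\Phi$ on $S_1$ is at least $(1+5\eps_1)\alpha\sigma$. So $\Phi(v)\geq(1+4\eps_1)\alpha\sigma$ with probability at least $e^{-2T}$. By the near invariance of the law of $v$, there is $v_0$ such that this inequality holds at $v_0+v_1-v_2$ for a proportion at least $e^{-3T}$ of $v_1,v_2\in B_1^+$. Put $\cA'=\cA-u_0-v_0$. For these pairs, stability gives
\[
\E_{b\in B_1}1_{\cA'}(b+v_1)1_{S'}(b+v_2)\geq(1+3\eps_1)\alpha\sigma.
\]
Expand the $k$-th moment of the left side and apply Cauchy--Schwarz. This gives
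\[
e^{-3T/k}(1+3\eps_1)\alpha\sigma\leq\|\cA'\|_{B_1}\|S'\|_{B_1}.
\]
Hence $\|\cA'\|_{B_1}\geq(1+\eps_1)\alpha$, and Lemma \ref{lem:sift} applies once more.
\end{proof}

Now let $\cA\subset[1,N]$ contain no progression \eqref{eq:pattern}, and suppose $|\cA|\geq4\delta N$. We shall show that $N<N_*:=\lceil\exp(w^{C_3})\rceil$ for a large constant $C_3$. This gives $\log\log N\ll\sqrt{L\log L}$, which implies Theorem \ref{thm:main}.

Suppose instead that $N\geq N_*$. By averaging, there is a stable Bohr set $B$ of length $N_*$, with no frequencies and radius $\asymp1$, such that $\fm(\cA,B)\geq\delta$. Put $R=\exp(w^{C_2})$ and $t=\lceil20\log R\rceil$, where $C_2$ will be chosen below. We iterate the following step. Its input is a set $\cA$ without progressions \eqref{eq:pattern} and a stable $B=B(\Theta,\rho,N)$ with $\alpha=\fm(\cA,B)\geq\delta$.

\textbf{Constructing uniform variables.} Put
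\[
\rho_1=\eta^2\rho/100,\qquad N_1=(\rho_1/2)^{|\Theta|+1}N,\qquad B_0=B(\Theta,\rho_1/t,N_1),\qquad\Omega=N/|B_0|.
\]
Thus $\Omega\leq(2t/\rho_1)^{2|\Theta|+2}$. Let $\pi$ be the law of the difference of two independent uniform elements of $B_0$. For $q\geq1$ put $\pi_q(n)=\pi(q^2n)/\pi(q^2\Z)$. Each $\pi_q$ has nonnegative Fourier transform.

Start with $q=1$. If $\widehat\pi_q(\theta)>1/2$ for some $\theta$ with $1<Q=\den\theta\leq R^{10}$, then
\[
Q^2\pi_q(Q^2\Z)=\sum_{b\bmod Q^2}\widehat\pi_q(b/Q^2)\geq3/2.
\]
In that case replace $q$ by $qQ$, which multiplies $q^2\pi(q^2\Z)$ by at least $3/2$. This quantity lies between $1$ and $2\Omega$ as long as $q^2\leq N$. So the process stops with $q\leq R^{O(\log\Omega)}$.

Let $B_1$ be a stable Bohr set with frequencies $q^2\Theta$, length $N_1/q^2$ and radius in $[\rho_1/(2t),\rho_1/t]$. Let $x,y',z$ be independent, each the sum of a uniform element of $B_1$ and $t$ independent samples of $\pi_q$. The set $B(q^2\Theta,\rho_1,N/q^2)$ has at least $N_1/q^2$ elements, so it contains some $d_0\geq N_1/(3q^2)$. Put $y=d_0+y'$. Then $x,y,z$ are $R^{10}$-uniform, and $|x|,|y'|,|z|\leq d_0/10$.

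The integers $-y-2z$, $x-z$, $2x+y$ form a progression with difference $x+y+z$. After multiplication by $q^2$, each of them lies in $B(\Theta,10\rho_1,N)$. For $n\in\Z$, the set $\cA_n=\{v:n+q^2v\in\cA\}$ contains no progression \eqref{eq:pattern}. Put
\[
f=\alpha^{-1}1_{\cA_n}(2x+y),\qquad g=\alpha^{-1}1_{\cA_n}(-y-2z),\qquad h=\alpha^{-1}1_{\cA_n}(x-z).
\]

\textbf{The case where one of $f,g,h$ is not $T$-spread for some $n$.} Form a Bohr set from $B_1^+$ by halving its frequencies and adding the frequency $1/2$, and make it stable. Its elements are doubles of elements of $B_1^+$. So they move the laws of $x,y,z$, of their doubles and of their negatives by at most $2\eta$. Lemma \ref{lem:rect} gives a stable $B'$ with
\[
\fm(\cA_n,B')\geq(1+\eps/25)\alpha.
\]
We repeat the step with $\cA_n$ and $B'$.

\textbf{The case where $f,g,h$ are $T$-spread for every $n$.} Their means are then at most $1+2\eps$. Choose $n$ at random from a translate of $B$ on which $\cA$ has density $\alpha$. By stability, each mean has expectation at least $1-2\eta/\alpha$. So for some $n$ all three means are at least $1-5\eps$. By Corollary \ref{cor:count} and the absence of progressions in $\cA_n$,
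\begin{equation}\label{eq:final}
\E\,fgh\,(\fS_R-\square)(x+y+z)\geq1/2.
\end{equation}

The Fourier transform of the law of $x$ has $L^1$ norm at most
\[
\sum_v\pi_q(v)^2\leq q^2/|B_0|\leq\Omega/d_0,
\]
and the same is true of $y$. Hence the joint law of $x-z$ and $x+y+z$ is a superposition of characters with total weight at most $(\Omega/d_0)^2$. Each character can be absorbed into the functions $f_i$ of Theorem \ref{thm:transfer}. Apply that theorem with $2d_0/3$ in place of $N$, so that $\psi=1$ on the range of $x+y+z$. The left side of \eqref{eq:final} is then $O(\delta^{-3}\Omega^2R^{-c})$. This is a contradiction if $R\geq(\Omega/\delta)^C$.

\textbf{The choice of constants.} Since densities are at most $1$, the first case can occur only $O(Lw)$ times. Each time, $|\Theta|$ and $\log(1/\rho)$ increase by at most $w^{O(1)}$. The exponent does not depend on $C_2$ or $C_3$, because $t$ enters only through $\log t\leq w$. So $\log\Omega\leq w^{C_0}$ throughout, with $C_0$ absolute. Take $C_2=C_0+2$, so that $R\geq(\Omega/\delta)^C$ and $R\geq\exp(w^2)$.

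Each step divides the length by at most $\exp(w^{O(C_2)})$. If $C_3$ is large enough, all lengths and all values of $d_0$ exceed $N_*^{1/2}$. The condition $q^2\leq N$ and the hypothesis on $R$ in Theorem \ref{thm:transfer} then hold at every step. The iteration must therefore reach the second case, which is impossible. This completes the proof of Theorem \ref{thm:main}.

\end{document}
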